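\documentclass[10pt, reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{enumitem}
\hypersetup{colorlinks,linkcolor={blue},citecolor={blue},urlcolor={red}}
\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cind}{\text{c-}\mathrm{ind}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
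\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}

\title[The integral categorical local Langlands conjecture]{Tate cohomology and the failure of the integral categorical local Langlands conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be a connected reductive group over a non-Archimedean local field $F$, and let $\ell$ be a prime different from the residue characteristic. Fargues and Scholze conjectured that, with integral $\ell$-adic coefficients, compact sheaves on $\Bun_G$ correspond to coherent complexes with nilpotent singular support on the stack of $L$-parameters. We show that this is false whenever $G(F)$ contains an elementary abelian $\ell$-subgroup which lies in no torus, and that no other singular support condition repairs it. This applies to ${\rm PGL}_2$ with $\ell=2$ and, after a finite extension of $F$, to every torsion prime of every group. The proof rests on a vanishing theorem for the generic Tate cohomology of Satake sheaves.
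\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected reductive group over a non-Archimedean local field $F$ whose residue field has $q$ elements and characteristic $p$, and fix a prime $\ell\neq p$. Treumann and Venkatesh \cite{TV} predicted that Tate cohomology for an automorphism of order $\ell$ preserves finite length of $\ell$-modular representations, and that it realises Langlands functoriality. The first prediction was proved by Dhar and Nadimpalli \cite{DN}, and the second by Feng \cite{Fe} for the parameters of Fargues and Scholze. The $\ell$-modular correspondence itself is expected to come from an equivalence of categories. In this note we test that expectation with Tate cohomology, using elementary abelian $\ell$-groups in place of cyclic ones.

Let $\Lambda$ be the ring of integers of an algebraic extension of $\mathbb{Q}_\ell(\sqrt q)$, or the residue field of such a ring. Put $\cD=\cD_{\rm lis}(\Bun_G,\Lambda)$, and let $\cD^\omega$ be its subcategory of compact objects. Let $X=[Z^1(W_F,\hG)_\Lambda/\hG]$ be the stack of $L$-parameters. We write $\Coh(X)$ for the category of bounded coherent complexes on $X$ with quasi-compact support. For a closed conical subset $Y$ of the stack of singularities of $X$, we write $\Coh_Y(X)$ for the subcategory of complexes with singular support in $Y$ (see \cite{AG} and \cite[Section VIII.2.2]{FS}). A representation $V$ of the $L$-group gives a Hecke operator $T_V$ on $\cD$, and a vector bundle on $X$ which we again denote by $V$. Under the spectral action, this vector bundle acts by $T_V$.

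\begin{conjecture}[{\cite[Conjecture I.10.2]{FS}}]\label{conj}
Suppose that $G$ is quasi-split, that $\Lambda$ is a ring of integers over which a Whittaker datum is defined, and that $\ell$ does not divide the order of $\pi_0Z(G)$. Then there is an equivalence $\cD^\omega\simeq\Coh_{\Nilp}(X)$, linear over ${\rm Perf}(X)$, which matches the Whittaker sheaf with the structure sheaf.
\end{conjecture}

Zou \cite{Zo} proved the conjecture for tori. For progress with $\overline{\mathbb{Q}}_\ell$-coefficients, where the nilpotence condition is automatic, see Hansen and Mann \cite{HM}. Zhu formulated parallel conjectures in \cite{Zh1} and studied their tame part in \cite{Zh2}, where he warns that the modular statements may need to be modified for very small primes, such as bad ones. We know of no earlier counterexample.

Call a finite subgroup of $G(F)$ \emph{toral} if it lies in a torus of $G_{\overline F}$. Our main result is the following.

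\begin{theorem}\label{main}
Suppose that $G(F)$ contains a non-toral elementary abelian $\ell$-subgroup. Then there is a representation $V$ of the $L$-group with the following property. For no $Y$ is there an exact equivalence $\LL:\cD^\omega\to\Coh_Y(X)$ such that $\LL(T_VA)\simeq V\otimes\LL(A)$ for all $A\in\cD^\omega$.
\end{theorem}

Recall from \cite{St} that $\ell$ is a \emph{torsion prime} of $G$ if it divides the order of $\pi_1(G_{\rm der})$, or if $G$ has a simple factor of type $B_n$ ($n\geq3$), $D_n$ ($n\geq 4$) or $G_2$ and $\ell=2$, of type $F_4$, $E_6$ or $E_7$ and $\ell\leq3$, or of type $E_8$ and $\ell\leq5$.

\begin{corollary}\label{examples}
Conjecture \ref{conj} is false in each of the following cases.
\begin{enumerate}
\item $G={\rm PGL}_n$, and $\ell$ divides both $n$ and $q-1$.
\item $\ell=2$, and $G\neq1$ is a split adjoint group whose Weyl group contains $-1$. This includes ${\rm PGL}_2$, ${\rm SO}_{2n+1}$, $G_2$, $F_4$ and $E_8$ over any $F$ with $p$ odd.
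\item $G$ is split, $\ell$ is a torsion prime of $G$ not dividing the order of $\pi_0Z(G)$, and $F$ is replaced by a sufficiently large finite separable extension.
\end{enumerate}
\end{corollary}

In the first case $\ell$ is a good prime, and it can be arbitrarily large.

The counterexamples come from Smith theory on the affine Grassmannian $\Gr_G$. Let $k$ be the residue field of $\mathbb{Q}_\ell(\sqrt q)$, and let $E\neq1$ be an elementary abelian $\ell$-subgroup of $G(F)$. Let $\cR\subset H^*(E,k)$ be the polynomial algebra generated by the Bocksteins of the homomorphisms $E\to\mathbb{Z}/\ell$. We call an $E$-equivariant complex \emph{negligible} if some non-zero homogeneous element of $\cR$ acts on it by zero. For a cyclic group acting on a finite dimensional vector space, this says that its Tate cohomology vanishes.

For $r\geq1$, let ${\rm St}_r$ be the Weyl module over $\mathbb{Z}_\ell$, of highest weight $(\ell^r-1)\widehat\rho$, for the simply connected cover of the derived group of $\hG$. Its reduction is the $r$-th Steinberg module. Set
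$$V_r=\End({\rm St}_r).$$
The centre acts trivially on $V_r$, and pinned automorphisms fix $\widehat\rho$, so $V_r$ is a representation of the $L$-group. We keep the same notation after a change of coefficients.

\begin{theorem}\label{satake}
If $E$ is not toral, then the Satake sheaf $S_{V_r}$ on $\Gr_G$, with coefficients in $k$, is negligible for all large $r$. If $E$ is toral, then no non-zero Satake sheaf is negligible.
\end{theorem}

The simplest instance of this phenomenon is the Klein four-group in ${\rm PGL}_2$, which has no fixed point on the minuscule Schubert variety $\mathbb{P}^1$. For a group such as $E_8$, every Schubert variety has a fixed point, and we argue with the growth of tensor powers instead. From Theorem \ref{satake} we obtain a sheaf $A$ on $\Bun_G$ which is not compact, although $T_{V_r}A$ is compact. Tensoring with a vector bundle does not change singular support, and this mismatch leads to Theorem \ref{main}. In the last section we study a condition which could replace nilpotent singular support, and we show that the two agree at very good primes.

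The localisation with respect to $\cR$ goes back to Quillen \cite{Qu}, and Smith theory on the Grassmannians of Fargues and Scholze was developed, for cyclic groups, in \cite{Fe}. The numerical invariant that we use comes from the generic Jordan types of \cite{FPS} and from the study of tensor powers in \cite{BS} and \cite{CEO}. Killing cohomology with large Steinberg modules is a classical device, going back to Haboush's proof of geometric reductivity.

\section{Proof of Theorem \ref{satake}}
Let $C$ be the completion of an algebraic closure of $F$, and let $F^s\subset C$ be the separable closure. In this section, spaces are diamonds over ${\rm Spd}\,C$, or increasing unions of these, and we do not distinguish a variety over $C$ from its diamond. All sheaves have coefficients in $k$, and all functors are derived. An equivariant complex on an $E$-space $Z$ is an object of $D_{\text{\'et}}([Z/E],k)$. An element $\zeta\in\cR$ of degree $d$ is a morphism $k\to k[d]$ of equivariant complexes on a point. It therefore defines a morphism $\cQ\to\cQ[d]$, natural in the equivariant complex $\cQ$, which is the action referred to above.

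\begin{proposition}\label{negligible}
\begin{enumerate}
\item Negligible complexes are stable under shifts, cones and direct summands, under $f^*$ and $f_!$ for equivariant maps $f$, and under tensor product with any equivariant complex.
\item A complex is negligible if it is negligible on each stratum of a finite $E$-stable stratification.
\item Let $D$ be a finite dimensional representation of $E$ over $C$, and let $Z\subset\mathbb{P}(D)$ be an $E$-stable locally closed subvariety without $E$-fixed points. Then every equivariant complex on a space which maps equivariantly to $Z$ is negligible.
\end{enumerate}
\end{proposition}
\begin{proof}
If $\zeta$ and $\zeta'$ kill two terms of a triangle, then $\zeta\zeta'$ kills the third. The action of $\zeta$ commutes with pullback and tensor product, and with $f_!$ by the projection formula. This gives (1), and (2) follows by excision.

For (3), it is enough to treat the constant sheaf on $Z$. Choose coordinates $u_i$ on $D$ which are eigenvectors for $E$, with characters $\chi_i$. As there are no fixed points, $Z$ is covered by the open sets $\{u_iu_j\neq0\}$ with $\chi_i\neq\chi_j$. On such a set, $u=u_i/u_j$ is an invertible eigenfunction with character $\chi\neq1$. On the quotient stack, the $\mu_\ell$-torsor defined by $\chi^{\pm1}$ is the torsor of $\ell$-th roots of the invariant function $u^\ell$. It lifts to the $\mu_{\ell^2}$-torsor of $\ell^2$-th roots of $u^\ell$. Hence the Bockstein of $\chi$, which is a non-zero element of $\cR$, vanishes there. We conclude by (2).
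\end{proof}

We next attach a real number to each object $N$ of the bounded derived category $D^b(kE)$ of finite dimensional $kE$-modules. Let $\gamma_1,\dots,\gamma_s$ be a basis of $E$, and let $\kappa=k(a_1,\dots,a_s)$ be a field of rational functions. Consider the flat homomorphism
$$\alpha:\kappa[t]/t^\ell\to\kappa E,\qquad t\mapsto\sum_i a_i(\gamma_i-1).$$
The quotient of $D^b(kE)$ by the perfect complexes is the stable category of $kE$-modules. So restriction along $\alpha$ gives an exact functor $\alpha^*$ from $D^b(kE)$ to the stable category of $\kappa[t]/t^\ell$. Write $\alpha^*N=\bigoplus_{i=1}^{\ell-1}J_i^{\oplus n_i}$, where $J_i=\kappa[t]/t^i$, and set
$$\delta(N)=\sum_{i=1}^{\ell-1}n_i\,\frac{\sin(i\pi/\ell)}{\sin(\pi/\ell)},\qquad b(N)=\sum_j\dim H^j(N).$$

\begin{proposition}\label{delta}
\begin{enumerate}
\item We have $\delta(N)=0$ if $N$ is negligible, and $\delta(N)\geq1$ otherwise.
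\item The function $\delta$ is additive on direct sums. If $N\to N'$ has negligible cone, then $\delta(N)=\delta(N')$.
\item We have $\delta(N\otimes N')=\delta(N)\delta(N')$.
\item We have $\delta(N)\leq b(N)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Perfect complexes are negligible and form a tensor ideal, so for (1) and (3) we may assume that $N$ and $N'$ are modules. A module is negligible exactly when its support variety is a proper subvariety of that of $k$. By the theorem of Avrunin and Scott \cite{AS}, the support variety is identified with the rank variety. The latter is a proper subvariety exactly when $\alpha^*N$ is free. This proves (1), and (2) follows.

The generic Jordan type of a tensor product is the tensor product of the generic Jordan types, that is, $\alpha^*(N\otimes N')\simeq\alpha^*N\otimes\alpha^*N'$ (\cite[Section 4]{FPS}, \cite[Theorem 4.2]{CFP}). Modulo free modules, the $J_i$ multiply by the Verlinde rule, and $J_i\mapsto\sin(i\pi/\ell)/\sin(\pi/\ell)$ is a ring homomorphism for this rule. This proves (3).

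The number of blocks $n(N)=\sum n_i$ is the dimension of the Tate cohomology group $\underline{\Hom}(J_1,\alpha^*N)$. It is therefore subadditive on triangles, and it equals $1$ on each shift of $k$. Since $E$ is an $\ell$-group, $N^{\otimes m}$ is an iterated extension of $b(N)^m$ shifts of $k$. Thus
$$\delta(N)^m=\delta(N^{\otimes m})\leq\ell\, n(N^{\otimes m})\leq\ell\, b(N)^m,$$
and (4) follows on letting $m\to\infty$.
\end{proof}

We now recall what we need from \cite[Chapter VI]{FS}. Let $\Gr_G=LG/L^+G$ be the $B_{\rm dR}^+$-affine Grassmannian over ${\rm Spd}\,C$. It depends only on the split group $G_{F^s}$, and tori and parabolic subgroups will be taken over $F^s$. The group $E$ acts through $E\subset G(F)\subset L^+G$. A cocharacter $\nu$ of a maximal torus $T$ defines a point $[\nu]$ of $\Gr_G$. For $\mu$ dominant, $\Gr_\mu$ denotes the $L^+G$-orbit of $[\mu]$. Let $\cS_G$ be the category of $L^+G$-equivariant complexes on $\Gr_G$ which are supported on finitely many orbits and have perfect stalks.
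\begin{enumerate}[label=(G\arabic*)]
\item There is an equivariant map $\pi_\mu:\Gr_\mu\to\Fl_\mu$ to the flag variety of $G$ of type $\mu$. Its fibres are iterated extensions of $\langle2\rho,\mu\rangle-\dim\Fl_\mu$ affine lines. The restriction to $\Gr_\mu$ of an object of $\cS_G$ is the pullback of a $G$-equivariant complex on $\Fl_\mu$ (\cite[Propositions VI.2.4 and VI.4.1]{FS}).
\item The category $\cS_G$ is monoidal under convolution. There is a monoidal equivalence $V\mapsto S_V$ from finite dimensional representations of $\hG$ over $k$ to the perverse objects of $\cS_G$, and $\dim V=b(R\Gamma(\Gr_G,S_V))$ (\cite[Section VI.8 and Theorem VI.11.1]{FS}).
\item A parabolic subgroup $P=MU$ gives a constant term functor $\CT_P:\cS_G\to\cS_M$, whose stalk at $[\nu]$ is $R\Gamma_c(LU\cdot[\nu],-)$. Up to a shift on each connected component, $\CT_P(S_V)$ is the Satake sheaf of the restriction of $V$ to the dual Levi subgroup $\hM\subset\hG$ determined by $P$ (\cite[Propositions VI.7.13 and VI.9.6, Section VI.11]{FS}).
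\item Let $B\supset T$ be a Borel subgroup with unipotent radical $U_B$. Let $\nu$ be antidominant for $B$, with $[\nu]\in\Gr_\mu$. Then $LU_B\cdot[\nu]$ meets $\Gr_{\mu'}$ only if $\mu'\geq\mu$, and it meets $\Gr_\mu$ only in $[\nu]$. This can be checked on geometric points, where it is \cite[Proposition 4.4.4]{BT}.
\end{enumerate}

The order of $E$ is invertible in $F$, so $H=Z_G(E)^0$ is a smooth reductive group. Let $S$ be a maximal torus of $H$, and put $M=Z_G(S)$. This is a Levi subgroup containing $E$, and $S$ is its maximal central torus. We choose $T$ inside $M$. The group $E$ is toral if and only if $M=T$.

Suppose first that $E$ is toral, and let $V\neq0$. If $\Gr_\mu$ is open in the support of $S_V$, then $S_V$ is a shift of a non-zero constant sheaf on $\Gr_\mu$. Its stalk at $[\mu]$ is a shift of a trivial $E$-module, since $E$ acts through the connected group $T$. This stalk is not negligible, which proves the second assertion of the theorem.

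For the rest of the section $E$ is not toral, so $M$ is not a torus. We claim that $E$ lies in no proper parabolic subgroup of $M_C$. Otherwise, having order invertible in $C$, it would lie in a proper Levi subgroup of $M_C$. The central torus of that Levi subgroup would be a torus of $H$ strictly larger than $S$, which is impossible.

The $L^+M$-orbits in $\Gr_M$ are therefore of two kinds. Those indexed by $\nu\in X_*(S)$ are points. Every other orbit maps to a flag variety of $M$ without $E$-fixed points. For $\cQ\in\cS_M$, and for a finite dimensional representation $W$ of $\hM$ over $k$, we set
$$\Phi(\cQ)=\bigoplus_{\nu\in X_*(S)}\cQ_{[\nu]}\in D^b(kE),\qquad\delta_M(W)=\delta(\Phi(S_W)).$$
Clearly $\delta_M$ is additive on direct sums, and $\delta_M(k)=1$.

\begin{proposition}\label{levi}
\begin{enumerate}
\item We have $\delta_M(W\otimes W')=\delta_M(W)\delta_M(W')$.
\item There is a representation $W$ with $\delta_M(W)<\dim W$.
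\item There is an exact sequence $0\to W_1\to W_2\to W_3\to0$ with $\delta_M(W_2)\neq\delta_M(W_1)+\delta_M(W_3)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) For $\cQ\in\cS_M$, let $\cQ^\circ$ be its restriction to the closed set of points $[\nu]$ with $\nu\in X_*(S)$, extended by zero. By Proposition \ref{negligible}, the map $\cQ\to\cQ^\circ$ has negligible cone. Convolution is given by
$$\cQ*\cQ'=m_!(p_1^*\cQ\otimes p_2^*\cQ'),$$
where $p_1,m:LM\times^{L^+M}\Gr_M\to\Gr_M$ are equivariant for the left action. So $\cQ*\cQ'$ is negligible whenever $\cQ$ is. If $\cQ$ is supported at a point $[\nu]$ with $\nu$ central, then $\cQ*\cQ'$ is the tensor product of $\cQ_{[\nu]}$ with the translate of $\cQ'$ by $\nu$. In this case it is also negligible whenever $\cQ'$ is. Hence, for any $\cQ$ and $\cQ'$, both maps
$$\cQ*\cQ'\to\cQ^\circ*\cQ'\to\cQ^\circ*\cQ'^\circ$$
have negligible cones. Since $\Phi(\cQ^\circ*\cQ'^\circ)=\Phi(\cQ)\otimes\Phi(\cQ')$, the claim follows from Proposition \ref{delta}.

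(2) Let $\theta$ be the highest root of a simple factor of $M$, and put $\mu=\theta^\vee$. The closure of the orbit $\Gr_\mu\subset\Gr_M$ is $\Gr_\mu\cup\{[0]\}$, and its dimension $d=\langle2\rho_M,\mu\rangle$ is even. The only positive root whose pairing with $\mu$ exceeds $1$ is $\theta$, so $\dim\Fl_\mu=d-1$. Let $j$ be the inclusion of $\Gr_\mu$, and define $W$ by $S_W={}^pH^0(j_!k[d])$. The stalk $N=\Phi(S_W)$ of this sheaf at $[0]$ lies in degrees $\leq-2$. We have a triangle
$$N'\to R\Gamma(\Gr_M,S_W)\to N,\qquad N'=R\Gamma_c(\Gr_\mu,k)[d],$$
and $H^i(N')=H^{i+d-2}(\Fl_\mu,k)$ by (G1). Thus $H^0(N')\neq0$, and Poincar\'e duality gives $\dim H^i(N')=\dim H^{2-i}(N')$. It follows that more than half of the cohomology of $N'$ lies in degrees $\geq0$. In these degrees, the first map of the triangle is injective on cohomology. Its total rank $e$ on cohomology therefore satisfies $2e>b(N')$, and we get
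$$\delta_M(W)\leq b(N)=\dim W+b(N')-2e<\dim W.$$

(3) Suppose that $\delta_M$ is additive on all exact sequences, and let $W\neq0$. The inclusion $k\subset W\otimes W^*$ gives $\delta_M(W)\delta_M(W^*)\geq1$. So $\delta_M(W)\neq0$, and then $\delta_M(W)\geq1$ by Proposition \ref{delta}(1). By additivity, $\delta_M$ is bounded below by the length. The highest weights of the composition factors of $W^{\otimes m}$ grow at most linearly in $m$. By Weyl's dimension formula, the dimensions of these factors are bounded by a polynomial $c(m)$. Hence
$$\delta_M(W)^m=\delta_M(W^{\otimes m})\geq(\dim W)^m/c(m)$$
for all $m$. This gives $\delta_M(W)\geq\dim W$ for every $W$, contradicting (2).
\end{proof}

The Steinberg modules enter through the following standard fact. For a finite dimensional representation $D$ of $\hG$ in characteristic $\ell$,
\begin{equation}\label{steinberg}
H^i(\hG,D\otimes V_r)=0\quad\text{for all $i>0$, if $r$ is large enough.}
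\end{equation}
Indeed, this group embeds in $\Ext^i({\rm St}_r,D\otimes{\rm St}_r)$, computed for the simply connected cover of the derived group. In characteristic $\ell$, the module ${\rm St}_r$ is both a Weyl module and a dual Weyl module. By the tensor identity and Kempf's vanishing theorem, $D\otimes{\rm St}_r$ has a good filtration as soon as $(\ell^r-1)\widehat\rho+\lambda$ is dominant for all weights $\lambda$ of $D$. The vanishing then follows from \cite[II.4.13]{Ja}.

\begin{corollary}\label{ct}
If $r$ is large enough, then $\Phi(\CT_P(S_{V_r}))$ is negligible for every parabolic subgroup $P$ with Levi factor $M$.
\end{corollary}
\begin{proof}
There are finitely many such $P$, so we may fix one, together with the embedding $\hM\subset\hG$. Let $x\in H^1(\hM,D)$, with $D=\Hom(W_3,W_1)$, be the class of the sequence in Proposition \ref{levi}(3). Since $\hG/\hM$ is affine, we have $H^1(\hM,D)=H^1(\hG,{\rm ind}_{\hM}^{\hG}D)$. So $x$ comes from $H^1(\hG,D')$ for a finite dimensional submodule $D'$ of the induced module. By \eqref{steinberg}, for large $r$ the unit $k\to V_r$ sends $x$ to zero in $H^1(\hM,D\otimes V_r)$.

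The unit $k\to\End(V_r)$ factors through the algebra $V_r$, acting on itself by left multiplication. Hence the sequence splits after tensoring with $V_r$, and Proposition \ref{levi}(1) gives
$$\delta_M(V_r)\big(\delta_M(W_2)-\delta_M(W_1)-\delta_M(W_3)\big)=0.$$
Therefore $\delta_M(V_r)=0$, and we conclude by (G3) and Proposition \ref{delta}(1).
\end{proof}

We can now finish the proof of Theorem \ref{satake}. Take $r$ as in the corollary and put $\cQ=S_{V_r}$. We show that $\cQ$ is negligible on each of the finitely many orbits $\Gr_\mu\subset\Gr_G$ in its support, by descending induction on $\mu$.

Let $\nu\in X_*(S)$ be such that $[\nu]\in\Gr_\mu$. Choose $P=MU$ so that every root in $U$ pairs non-positively with $\nu$. As $\nu$ is central in $M$, it is antidominant for any Borel subgroup $B$ with $T\subset B\subset P$. Put $Z=LU\cdot[\nu]$, and consider the triangle
$$R\Gamma_c(Z\setminus\{[\nu]\},\cQ)\to\CT_P(\cQ)_{[\nu]}\to\cQ_{[\nu]}.$$
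By (G4), the set $Z\setminus\{[\nu]\}$ meets only orbits $\Gr_{\mu'}$ with $\mu'>\mu$, so the first term is negligible by induction. The second term is negligible by Corollary \ref{ct}. Hence $\cQ_{[\nu]}$ is negligible.

By (G1), we have $\cQ|_{\Gr_\mu}=\pi_\mu^*\cQ'$ for a $G$-equivariant complex $\cQ'$ on $\Fl_\mu$. By Proposition \ref{negligible}(3), it is negligible away from the fixed locus $\Fl_\mu^E$. Taking $E$-invariants is exact on $C$-vector spaces, so ${\rm Lie}(H)$ surjects onto each tangent space of $\Fl_\mu^E$. Thus $\Fl_\mu^E$ is a finite disjoint union of open and closed $H$-orbits, each of which is a flag variety of $H$.

Such an orbit $O$ contains a point $y$ fixed by $S$. The stabiliser of $y$ is a parabolic subgroup of $G$ containing $S$ and $E$. It meets $M$ in a parabolic subgroup of $M$ containing $E$, so it contains $M$. It follows that $y=\pi_\mu([\nu])$ for some $\nu\in X_*(S)$, and so $\cQ'_y=\cQ_{[\nu]}$ is negligible. The orbit map $H\to O$ has sections over the members of a finite Zariski cover of $O$. Since $H$ commutes with $E$, each section identifies $\cQ'$, as an $E$-equivariant complex on that open set, with the pullback of $\cQ'_y$ from a point. So $\cQ'$ is negligible on $O$. By Proposition \ref{negligible}(2), it is negligible on $\Fl_\mu$. This completes the induction, and a last application of Proposition \ref{negligible}(2) proves the theorem. \qed

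\section{Proof of Theorem \ref{main}}
For $b\in B(G)$, let $i_b$ be the inclusion of the corresponding stratum of $\Bun_G$. Sheaves on this stratum form the derived category $D(G_b(F),\Lambda)$ of smooth representations. We use the following properties of compact objects.
\begin{enumerate}[label=(B\arabic*)]
\item An object $A\in\cD$ is compact if and only if $i_b^*A$ is zero for almost all $b$ and compact for all $b$. The compact objects of $D(G_b(F),\Lambda)$ form the thick subcategory generated by the $\cind_{K'}^{G_b(F)}\Lambda$, with $K'$ open and pro-$p$ (\cite[Proposition VII.7.4]{FS}).
\item Hecke operators preserve compact objects (\cite[Theorem IX.2.2]{FS}).
\item If $A$ and $A'$ are compact, then $\Hom(A,A'[n])=0$ for all large $n$.
\end{enumerate}
To see (B3), note that each $i_b^*$ has a left adjoint (\cite[Proposition VII.7.2]{FS}). The functors $A'\mapsto(i_b^*A')^{K'}$ are thus corepresented by compact objects, and these generate $\cD^\omega$ as a thick subcategory. For $A'$ compact, the complex $i_b^*A'$ is bounded by (B1), and (B3) follows.

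Fix a non-toral elementary abelian $\ell$-subgroup $E\subset G(F)$, of rank $s$. By Theorem \ref{satake}, we may fix $V=V_r$ and a non-zero homogeneous element $\zeta\in\cR$ which kills $S_V$. Its degree $d$ is positive, since $S_V\neq0$.

\begin{proposition}\label{object}
There are a bounded complex $\Pi\in D(G(F),\Lambda)$ and a morphism $z:A\to A[d]$, where $A=i_{1!}\Pi$, such that $\Pi$ is not compact, the cone of $z$ is compact, and $T_V(z)=0$. In particular, $T_VA$ is compact and $A$ is not.
\end{proposition}
\begin{proof}
Complete $\zeta$ to a homogeneous system of parameters $\zeta,\zeta_2,\dots,\zeta_s$ of $\cR$. This is a regular sequence on $H^*(E,k)$, which is a finite free $\cR$-module. Let $N\in D^b(kE)$ be the tensor product of the cones of the maps $\zeta_i:k[-\deg\zeta_i]\to k$, for $2\leq i\leq s$. Then
$$H^*(E,N)=H^*(E,k)/(\zeta_2,\dots,\zeta_s)$$
is non-zero in infinitely many degrees. On the other hand, the cone of $\zeta:N\to N[d]$ has finite dimensional $E$-cohomology. As $kE$ is local and self-injective, this cone is a perfect complex.

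Choose an open pro-$p$ subgroup $K^+$ of $G(F)$ normalised by $E$, and put $K=E\ltimes K^+$. We inflate complexes from $E$ to $K$, and set
$$I(N)=i_{1!}\,\cind_K^{G(F)}N\in D_{\text{\'et}}(\Bun_G,k).$$
We claim that $T_VI(\zeta):T_VI(N)\to T_VI(N)[d]$ is zero. We may compute after base change to ${\rm Spd}\,C$, which does not change the category of sheaves on $\Bun_G$ (\cite[Proposition VII.7.3]{FS}). With torsion coefficients, $T_V=p_{2*}(p_1^*(-)\otimes S_V)$, where $p_1$ and $p_2$ are the two projections from the Hecke stack (\cite[Section IX.2]{FS}). We have $I(N)=f_!N$ for the separated \'etale map $f:[{\rm Spd}\,C/K]\to\Bun_G$. By Beauville--Laszlo gluing, the base change of $f$ along $p_1$ is a map $f'$ from $[\Gr_G/K]$ to the Hecke stack. Base change and the projection formula give
$$T_VI(N)=p_{2*}f'_!(S_V\otimes N),$$
naturally in $N$. (Exchanging the two legs of the Hecke stack twists $V$ by the Chevalley involution, which does not change the isomorphism class of $V_r$.)

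It is thus enough to see that $\zeta$ kills $S_V$ on $[\Gr_G/K]$. The map $g:[\Gr_G/E]\to[\Gr_G/K]$ has profinite fibre $K^+$. Averaging over this pro-$p$ group shows that $S_V$ is a direct summand of $g_*g^*S_V$. Since $\zeta$ kills $g^*S_V$, the claim follows.

It remains to change coefficients. Let $\varpi$ be a uniformizer of $\mathbb{Q}_\ell(\sqrt q)$. Then $\overline\Lambda=\Lambda/\varpi\Lambda$ is a non-zero $k$-algebra, and it is perfect as a $\Lambda$-module. With coefficients in $k$, lisse and \'etale sheaves on $\Bun_G$ agree (\cite[Proposition VII.6.6]{FS}). Hecke operators commute with extension and restriction of scalars. We set
$$\Pi=\cind_K^{G(F)}(N\otimes_k\overline\Lambda),\qquad A=I(N)\otimes_k\overline\Lambda,\qquad z=I(\zeta)\otimes1,$$
all viewed with coefficients in $\Lambda$. Then $T_V(z)=0$. The cone of $z$ lies in the thick subcategory generated by $i_{1!}\,\cind_{K^+}^{G(F)}\overline\Lambda$, so it is compact. Its image under $T_V$ is $T_VA[d]\oplus T_VA[1]$, so $T_VA$ is compact by (B2).

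If $K'$ is an open pro-$p$ subgroup of $G(F)$, then $E$ acts freely on $G(F)/K'$. So every compact object of $D(G(F),\Lambda)$ has bounded $E$-cohomology. The restriction of $\Pi$ to $K$ has $N\otimes_k\overline\Lambda$ as a direct summand, and the $E$-cohomology of this summand is unbounded. Hence $\Pi$ is not compact.
\end{proof}

A functor defined on $\cD^\omega$ cannot be applied to $A$ itself. We apply it to the fibres of the powers of $z$ instead.

\begin{proposition}\label{gap}
Let $\LL:\cD^\omega\to\Coh(X)$ be a fully faithful exact functor such that $\LL(T_VA')\simeq V\otimes\LL(A')$ for all $A'\in\cD^\omega$. Then there are $\cF^+,\cF^-\in\Coh(X)$, each with the same singular support as $\LL(T_VA)$, such that $\Hom(\cF^+,\cF^-[n])\neq0$ for arbitrarily large $n$.
\end{proposition}
\begin{proof}
For $n\geq1$, let $A_n$ be the fibre of $z^n:A\to A[nd]$. The two ways of writing $z^{n+1}$ as a composite of $z$ and $z^n$ give triangles
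\begin{equation}\label{triangles}
A_n\to A_{n+1}\to A_1[nd],\qquad A_1\to A_{n+1}\to A_n[d].
\end{equation}
So every $A_n$ is compact. Put $\cF_n=\LL(A_n)$ and $\cG=\LL(T_VA)$. Since $T_V(z)=0$, we have
\begin{equation}\label{split}
V\otimes\cF_n\simeq\cG\oplus\cG[nd-1].
\end{equation}
Choose $c\geq0$ such that $\cF_1$ and $\cG$ lie in degrees $[-c,c]$. From now on, let $nd\geq2c+2$, and set
$$\cF_n^+=\tau^{\geq-c}\cF_n,\qquad\cF_n^-=\tau^{\leq-c-1}\cF_n.$$
Tensoring with $V$ commutes with truncation, so \eqref{split} gives
$$V\otimes\cF_n^+\simeq\cG,\qquad V\otimes\cF_n^-\simeq\cG[nd-1].$$
On the scheme $Z^1(W_F,\hG)_\Lambda$, the bundle $V$ is free of positive rank. Coherence, support and singular support are all tested on this scheme. Hence the $\cF_n^\pm$ belong to $\Coh(X)$ and have the same singular support as $\cG$. We also see that $\cF_n^-$ lies in degrees $\leq c-nd+1$.

We now apply $\LL$ to the triangles \eqref{triangles}. The complex $\cF_1[nd]$ lies in degrees $\leq-c-2$, so the first triangle gives $\cF_n^+\simeq\cF_{n+1}^+$. By the second, the map $\cF_{n+1}\to\cF_n[d]$ is an isomorphism on cohomology in degrees $\leq-c-2$. Applying $\tau^{\leq-c-1-d}$ to it, we get $\cF_{n+1}^-\simeq\cF_n^-[d]$. So there are objects $\cF^\pm$, independent of $n$, and triangles
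$$\cF^-[nd]\to\cF_n\to\cF^+\to\cF^-[nd+1].$$

Suppose that $\Hom(\cF^+,\cF^-[m])=0$ for all large $m$. Then these triangles split for all large $n$. As $\cD^\omega$ is idempotent complete and $\LL$ is fully faithful, we have $\cF^\pm=\LL(A^\pm)$ for compact objects $A^\pm$, and
$$A_n\simeq A^+\oplus A^-[nd]\quad\text{for all large $n$.}$$
The complexes $\Pi$ and $i_1^*A^\pm$ are bounded. Choose $a$ such that $\Pi$ and $i_1^*A^+$ lie in degrees $\geq a$. For large $n$, the decomposition above gives $\tau^{\geq a}i_1^*A_n\simeq i_1^*A^+$. The triangle $\Pi[nd-1]\to i_1^*A_n\to\Pi$ gives $\tau^{\geq a}i_1^*A_n\simeq\Pi$. So $\Pi\simeq i_1^*A^+$ is compact by (B1), which contradicts Proposition \ref{object}.
\end{proof}

Theorem \ref{main} now follows. Suppose that $\LL$ is an equivalence onto $\Coh_Y(X)$. Then $\LL(T_VA)$ has singular support in $Y$, and hence so do $\cF^+$ and $\cF^-$. These are therefore images of compact objects. By (B3), we get $\Hom(\cF^+,\cF^-[n])=0$ for all large $n$, contradicting Proposition \ref{gap}. \qed

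\begin{proof}[Proof of Corollary \ref{examples}]
In each case $G$ is split and $\ell$ does not divide the order of $\pi_0Z(G)$, so the conjecture applies. We have to find a non-toral elementary abelian $\ell$-subgroup of $G(F)$.

(1) Let $\omega\in F$ be a primitive $\ell$-th root of unity. Let $x$ be the matrix ${\rm diag}(1,\omega,\dots,\omega^{\ell-1})$ and let $y$ be the cyclic shift matrix of size $\ell$. Repeat each of them $n/\ell$ times along the diagonal. Their commutator is a scalar different from $1$. So their images in ${\rm PGL}_n(F)$ generate $(\mathbb{Z}/\ell)^2$, and this group is not toral, because the preimage in ${\rm GL}_n$ of a maximal torus is commutative.

(2) Let $T$ be a split maximal torus. The Chevalley involution, which acts on $T$ by inversion, is defined over $F$. It is inner because the Weyl group contains $-1$, and it is an element of $G(F)$ because $G$ is adjoint. Together with $T[2]$, it generates an elementary abelian $2$-group of rank $\dim T+1$. Such a group cannot lie in a torus of $G$.

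(3) By a theorem of Steinberg \cite[Theorem 2.28]{St}, a prime $\ell$ different from the characteristic is a torsion prime exactly when $G(\overline F)$ contains a non-toral elementary abelian $\ell$-subgroup $E$. The scheme $\Hom(E,G)$ is smooth, and its conjugacy classes are open. So $E$ is conjugate to a subgroup of $G(F^s)$, which is defined over a finite separable extension of $F$.
\end{proof}

\section{Boundedness of extensions}
Property (B3) suggests what should take the place of nilpotent singular support. In this section we take $\Lambda=\overline{\mathbb{F}}_\ell$. We say that $\cF\in\Coh(X)$ is \emph{$\Ext$-bounded} if, for each finite dimensional representation $V$ of the $L$-group, the group $\Ext_X^n(V\otimes\cF,V\otimes\cF)$ vanishes for all large $n$.

We recall the description of singular support from \cite[Section VIII.2.2]{FS}. The pullback of $\cF$ to $Z^1(W_F,\hG)_\Lambda$ is supported on a $\hG$-stable open and closed affine subscheme $Z$. This is a closed subscheme of some $\hG^m$, on which $\hG$ acts by twisted conjugation. The scheme $\Sing(Z)$ is a closed subscheme of $Z\times\hg^*$, and its fibre over a parameter $\varphi$ is $H^0(W_F,\hg^*(1))$. Put
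$$\mathcal{A}=\mathcal{O}(\hG^m)\otimes\Sym(\hg),\qquad\cE=\Ext_Z^*(\cF,\cF),$$
with $\hg$ in degree $2$. By a theorem of Gulliksen, $\cE$ is a finitely generated graded module over $\mathcal{O}(\Sing(Z))$, and hence over $\mathcal{A}$. This structure is $\hG$-equivariant, and the support of $\cE$ is the singular support of $\cF$. The singular support is nilpotent if, for each of its points $(\varphi,\xi)$, the closure of the orbit of $\xi$ contains $0$. Equivalently, the homogeneous elements of positive degree in $\Sym(\hg)^{\hG}$ act nilpotently on $\cE$.

\begin{theorem}\label{bounded}
Every $\Ext$-bounded complex has nilpotent singular support. If $\ell$ is very good for $\hG$, then the converse holds.
\end{theorem}
\begin{proof}
Let $\cF$ be $\Ext$-bounded, and let $f\in\Sym^j(\hg)^{\hG}$ with $j>0$. Put $\mathcal{C}=R\Hom_Z(\cF,\cF)$, a bounded below complex of $\hG$-modules. The obstruction to lifting the invariant class $f\cdot{\rm id}\in H^{2j}(\mathcal{C})$ to $H^{2j}(\hG,\mathcal{C})$ is an element of $H^{2j+1}(\hG,\tau^{<2j}\mathcal{C})$. It comes from $H^{2j+1}(\hG,D)$ for a finite dimensional subcomplex $D$, concentrated in degrees $<2j$. By \eqref{steinberg}, we have $H^{2j+1}(\hG,D\otimes V_r)=0$ for large $r$. So $f\otimes1$ lifts to $H^{2j}(\hG,\mathcal{C}\otimes V_r)$. Using the map $V_r\to\End(V_r)$, we obtain a class in $\Ext_X^{2j}(V_r\otimes\cF,V_r\otimes\cF)$ whose pullback to $Z$ is multiplication by $f$. This class is nilpotent, because $\cF$ is $\Ext$-bounded. Hence $f$ acts nilpotently on $\cE$.

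Now let $\ell$ be very good, and let $\cF$ have nilpotent singular support. The same is then true of each $V\otimes\cF$, so it is enough to show that $\Ext_X^*(\cF,\cF)$ is bounded. The modules $\mathcal{O}(\hG^m)$ and $\Sym(\hg)$ have good filtrations, and so does their tensor product (\cite[II.4.20--II.4.22]{Ja}). Thus $H^*(\hG,\mathcal{A})=\mathcal{A}^{\hG}$. By the theorem of Touz\'e and van der Kallen \cite{TK}, this is a finitely generated algebra, and $H^*(\hG,\cE)$ is a finitely generated module over it.

Let $(\varphi,\xi)$ be a point of the singular support with $\xi\neq0$. Fix a norm on cocharacters which is invariant under the Weyl group and the Galois action. Let $\lambda$ be an optimal destabilising cocharacter of $\xi$. By Kempf's theorem \cite{Ke}, the optimal cocharacters form a single orbit under the unipotent radical of the parabolic subgroup defined by $\lambda$. For $w\in W_F$, the element $\varphi(w)$ of the $L$-group preserves the line through $\xi$, so it permutes these cocharacters. Hence $u^{-1}\varphi(w)$ commutes with $\lambda$ for some $u$ in that unipotent radical. It follows that $\lambda(t)\cdot(\varphi,\xi)$ has a limit of the form $(\varphi_0,0)$ as $t\to0$.

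Every homogeneous element of positive degree in $\mathcal{A}^{\hG}$ therefore vanishes on the singular support, and so acts nilpotently on $\cE$. By finite generation, $H^a(\hG,\cE^b)$ is non-zero for only finitely many pairs $(a,b)$. The spectral sequence $H^a(\hG,\cE^b)\Rightarrow\Ext_X^{a+b}(\cF,\cF)$ completes the proof.
\end{proof}

\begin{corollary}
Suppose that there is a fully faithful exact functor $\LL:\cD^\omega\to\Coh(X)$ which takes each $T_V$ to tensor product with $V$. Then its image consists of $\Ext$-bounded complexes, and so lies in $\Coh_{\Nilp}(X)$. If $G(F)$ contains a non-toral elementary abelian $\ell$-subgroup, then some complex with nilpotent singular support is not $\Ext$-bounded.
\end{corollary}
\begin{proof}
The first assertion follows from (B2), (B3) and Theorem \ref{bounded}. For the second, take the complex $\cF^+\oplus\cF^-$ of Proposition \ref{gap}.
\end{proof}

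\begin{remark}\normalfont
Theorem \ref{bounded} suggests restating the modular form of Conjecture \ref{conj} with $\Ext$-bounded complexes in place of $\Coh_{\Nilp}(X)$. This changes nothing at very good primes. We do not prove the restated conjecture. Theorem \ref{main} says nothing against the conjecture with $\overline{\mathbb{Q}}_\ell$-coefficients, nor against the integral conjecture at primes which are not torsion primes. In particular it does not apply to ${\rm GL}_n$, which has no torsion primes. It also leaves open the formulation in \cite{Zh2}, where all coherent complexes are allowed and the automorphic category is enlarged. The complex $\Pi$ of Proposition \ref{object} belongs to the enlarged category of representations used there.
\end{remark}

\end{document}
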